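\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\HL}{M_{\mathrm{HL}}}

\title[Endpoint bounds for the helical maximal function]{Endpoint bounds for the helical maximal function with arbitrary sets of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

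\begin{document}

\begin{abstract}
For a non-degenerate curve in $\R^n$, $n\ge3$, and every $1<p<\infty$ other than $n/(n-1)$, we characterise the sets of dilations whose maximal function is of restricted weak type $(p,p)$. The characterisation is false at the excluded exponent. For sets built from convex sequences we also characterise the strong type endpoint bound. The proof combines a one-sided smoothing inequality with an inverse theorem for near-extremisers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Fix $n\ge3$ and a smooth curve $\gamma\colon[0,1]\to\R^n$ which is \emph{non-degenerate}, meaning that $\det(\gamma',\dots,\gamma^{(n)})$ never vanishes. For a set of dilations $E\subset(0,\infty)$ put
\[
A_tf(x):=\int_0^1f(x-t\gamma(s))\ud s,\qquad M_Ef(x):=\sup_{t\in E}|A_tf(x)|.
\]
The choice $E=(0,\infty)$ gives the helical maximal function. Beltran, Guo, Hickman and Seeger \cite{BGHS} and, independently, Ko, Lee and Oh \cite{KLO1} proved that for $n=3$ it is bounded on $L^p$ precisely when $p>3$. The sharp range $p>n$ is now known in every dimension \cite{GMO,GOS}. This paper concerns the behaviour \emph{at} the critical exponent, for every set $E$.

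Let $N(S,\delta)$ be the least number of intervals of length $\delta$ which cover $S$, and write
\[
E_j:=2^{-j}E\cap[1,2],\qquad \beta(p):=\min\{p-1,\,p/n\}.
\]
The two terms in the minimum agree at $p=n/(n-1)$. Recall that $M_E$ is of restricted weak type $(p,p)$ if $|\{M_E\one_F>\lambda\}|\le C\lambda^{-p}|F|$ for all Borel sets $F$ and all $\lambda>0$.

\begin{theorem}\label{rwt thm}
Let $1<p<\infty$, $p\ne n/(n-1)$ and $E\subset(0,\infty)$. Then $M_E$ is of restricted weak type $(p,p)$ if and only if
\begin{equation}\label{cond}
\sup_{j\in\Z}\,\sup_{k\ge0}\,2^{-k\beta(p)}N(E_j,2^{-k})<\infty.
\end{equation}
\end{theorem}

Every set satisfies \eqref{cond} when $p=n$. The full helical maximal function is therefore of restricted weak type $(n,n)$, and interpolation with $L^\infty$ recovers the theorems just quoted. More generally, if $b$ is the infimum of the exponents for which $\sup_jN(E_j,\delta)=O(\delta^{-b})$, then the critical exponent of $M_E$ is $\max\{1+b,nb\}$.

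For a natural class of sets the strong type bound can be characterised as well. By a \emph{convex sequence} we mean a finite or infinite monotone sequence whose consecutive gaps do not increase.

\begin{theorem}\label{strong thm}
Let $1<p<n$, $p\ne n/(n-1)$, and suppose that each $E_j$ is empty or a convex sequence. Then $M_E$ is bounded on $L^p(\R^n)$ if and only if
\begin{equation}\label{cond+}
\sup_{j\in\Z}\,\sum_{k\ge0}2^{-k\beta(p)}N(E_{j+k},2^{-k})<\infty.
\end{equation}
\end{theorem}

For instance, if $E=\{1+m^{-a}:m\ge1\}$ with $a>0$ and $a\ne n-2$, then $M_E$ is bounded on $L^p$ exactly in the closed range $p\ge\max\{2+a,n\}/(1+a)$.

The excluded exponent in Theorem~\ref{rwt thm} is a true exception, and Theorem~\ref{strong thm} does not extend to all sets.

\begin{theorem}\label{counter thm}
Let $n/(n-1)\le p<n$. There is a set $E\subset[1,2]$ which satisfies \eqref{cond} and \eqref{cond+}, but for which $M_E$ is not of weak type $(p,p)$. If $p=n/(n-1)$, then $E$ can be chosen so that $M_E$ is not even of restricted weak type $(p,p)$.
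\end{theorem}

We do not obtain a characterisation at $p=n/(n-1)$, nor one of the strong type endpoint bound for general $E$.

\subsection{Comparison with previous results}
The first $L^p$ bounds for the helical maximal function with $p<\infty$ are due to Pramanik and Seeger \cite{PS}. After the case $n=3$ was settled, Ko, Lee and Oh \cite{KLO2} obtained the range $p>2n-2$, and Gan, Maldague and Oh \cite{GMO} the range $p>\max\{n,2n-4\}$. The latter is the limit of the local smoothing method \cite{BH}. Oh and Woo \cite{OW} passed this limit, and Gan, Oh and Shin \cite{GOS} reached $p>n$. All these results concern $E=(0,\infty)$ and an open range of exponents.

For restricted dilation sets, the endpoint Sobolev estimates of \cite{PS,BGHS2,KLO2} can be combined with Bourgain's interpolation argument \cite{B}. This gives Theorem~\ref{rwt thm} for $E\subset[1,2]$ and $p<(2n-2)/(2n-3)$. For larger $p$ the Sobolev estimate that this argument needs is false \cite{BGHS2}.

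Our statements are modelled on the theory for spheres. There the critical exponent was found by Seeger, Wainger and Wright \cite{SWW}. Seeger, Tao and Wright \cite{STW} proved endpoint bounds under conditions of the form \eqref{cond} and \eqref{cond+}, including the case of convex sequences. They also showed that the circular maximal function is not of restricted weak type $(2,2)$. Theorem~\ref{counter thm} shows that in higher dimensions this failure persists at the exponent $n/(n-1)$, although not at the exponent $n$.

\subsection{Overview of the argument}
Two examples govern the size of $\{M_E\one_F>\lambda\}$. In the \emph{focusing} example $F$ is a ball of radius $\lambda$, and in the \emph{Knapp} example it is a plank of dimensions $\lambda\times\lambda^2\times\dots\times\lambda^n$. The first dominates for $p<n/(n-1)$ and the second for $p>n/(n-1)$.

At frequency $R$ one would like $A_t$ to have $L^q$ norm $O(R^{-1/q})$ for all $q>n$. This fails for $q<2n-2$. We show that it becomes true once a small multiple of a positive average over nearby curves is subtracted. That term is itself bounded by a maximal function, and can be absorbed. Together with duality, this settles the focusing case.

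In the Knapp case the same argument loses a factor $\lambda^{-\e}$. To remove it we prove an inverse theorem: in a near-extremal configuration both $F$ and the level set are made up of well-filled planks. Planks with different directions cannot overlap much, for otherwise the sets would be thick enough for a better estimate to apply. The problem therefore splits into almost independent problems on shorter arcs. Each splitting costs a factor $1+o(1)$, and the product of these factors converges.

Several ideas are borrowed. The frequency decomposition is a variant of those in \cite{PS,BGHS,KLO2,GMO}, and the iteration over scales follows \cite{PS,BGHS2}. Our weighted decoupling lemma is a form of the refined decoupling of \cite{GIOW}; another weighted form appears in \cite{CLPY}. The closest earlier work is \cite{GOS}, where refined decoupling and the high--low method of \cite{GSW} are applied to the helical maximal function. The inverse theorem is in the spirit of Christ's analysis of quasi-extremals \cite{C}, and the splitting into arcs resembles the broad/narrow method of \cite{BG}.

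\subsection*{Outline of the paper}
\begin{itemize}
\item In \S\ref{atomic sec} the positive results are reduced to an estimate for atoms, Proposition~\ref{atomic prop}.
\item In \S\ref{sym sec} we describe the families of curves and the rescaling.
\item In \S\ref{key sec} we state the one-sided smoothing inequality.
\item In \S\S\ref{band sec}--\ref{main sec} we prove Proposition~\ref{atomic prop}.
\item In \S\ref{smoothing sec} we prove the one-sided smoothing inequality.
\item In \S\ref{nec sec} we establish the necessary conditions and Theorem~\ref{counter thm}.
\end{itemize}

\subsection*{Notational conventions}
Implicit constants may depend on $n$, on the exponents, on $\e$, and on the curve or family of curves. Exponents written $c$ or $C$ are positive, may change from line to line, and never depend on $\e$. We put $[u]:=\max\{u,1/u\}$ and $u_+:=\max\{u,0\}$. The Hardy--Littlewood maximal operator is $\HL$. A superscript $\gamma$ on $A_t$ or $M_E$ specifies the curve, and $A_t^J$ denotes the integral over $s\in J$ only.

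Fix $\psi\in C_c^\infty([-2,2])$ with $\psi=1$ on $[-1,1]$. Let $P_1$ have multiplier $\psi(|\xi|)$, and for dyadic $R\ge2$ let $P_R$ have multiplier $\psi(|\xi|/R)-\psi(2|\xi|/R)$. Fix also a function $\Phi\sim(1+|x|)^{-n-1}$ with integral $1$ and Fourier support in the unit ball. Convolution with $R^n\Phi(R\,\cdot)$ is denoted by $\Phi_R$, so that $|P_Rf|\lesssim\Phi_R|f|$.

\section{Atomic estimates vs maximal bounds}\label{atomic sec}

It is enough to treat finite sets of dilations, with uniform constants. Indeed, one may assume that $F$ is open. Then $t\mapsto A_t\one_F(x)$ is lower semicontinuous, so $E$ may be replaced by a countable dense subset.

\begin{definition}\label{hyp def}
Let $0<\lambda\le1\le D$, $N_*>0$ and $0<\beta_0\le\beta_1\le1$. We consider two cases.
\begin{itemize}
\item \emph{Focusing case}: $\beta_1<1/(n-1)$. Put $\delta_*:=\lambda$ and $B:=N_*$.
\item \emph{Knapp case}: $\beta_0>1/(n-1)$. Put $\delta_*:=\lambda^n$ and $B:=\lambda N_*$. If $\beta_1=1$, we also require $N_*\ge D\lambda^{-n}$.
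\end{itemize}
A finite set $E\subset[1,2]$ is \emph{admissible} if
\begin{equation}\label{hyp}
N(E,\delta/D)\le N_*\max\{(\delta_*/\delta)^{\beta_0},(\delta_*/\delta)^{\beta_1}\}\qquad\text{for all }0<\delta\le1.
\end{equation}
For $F,G\subset\R^n$ of finite measure we write $\fm(F,G):=\lambda|G|+B|F|$.
\end{definition}

Constants will not depend on $\lambda$, $D$, $N_*$ or the admissible set. A function $f$ is \emph{$\rho$-atomic on $F$} if $F$ is a finite union of dyadic cubes of side $\rho$, $|f|\le\one_F$, and $f$ has integral zero on each of the cubes.

\begin{proposition}\label{atomic prop}
Let $E$ be admissible with $D=1$. If $f$ is $\rho$-atomic on $F$ and $\rho\le1$, then
\[
\int_GM_Ef\lesssim[\rho/\delta_*]^{-c}\,\fm(F,G)\qquad\text{for all }G.
\]
\end{proposition}

We apply this through the Calder\'on--Zygmund decomposition. Let $f$ be bounded and integrable. Let $O^i$ be the union of the maximal dyadic cubes on which the mean of $|f|$ exceeds $2^i$, and let $g^i$ be obtained by replacing $f$ with its mean on each of these cubes. Then $|g^i|\le2^{i+n}$ and $f=\sum_i(g^{i+1}-g^i)$. The $i$th term vanishes off $O^i$ and has integral zero on each maximal cube of $O^i$. Sorting the cubes by size gives
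\begin{equation}\label{CZ}
f=C\sum_{i,m\in\Z}2^if^i_m,\qquad f^i_m\text{ is $2^m$-atomic on }F^i_m,\qquad O^i=\bigsqcup_mF^i_m.
\end{equation}

\begin{proof}[Proof of sufficiency in Theorem~\ref{rwt thm}]
By interpolation with $L^\infty$ we may assume $p\le n$. For every $\lambda\le1$, each $E_j$ is admissible with $D=1$, $\beta_0=\beta_1=\beta(p)$ and $N_*=C\delta_*^{-\beta(p)}$. In both cases $B=C\lambda^{1-p}$.

Let $f^i:=\sum_mf^i_m$. Partition a given set $G$ into sets $G_j$ on which the supremum defining $M_Ef^i$ is attained in $2^jE_j$. On $G_j$ the cubes of side greater than $2^j$ contribute $O(\HL\one_{O^i})$. Proposition~\ref{atomic prop}, dilated by $2^j$, therefore gives
\[
\int_GM_Ef^i\lesssim\int_G\HL\one_{O^i}+\sum_{m\le j}[2^{m-j}/\delta_*]^{-c}\big(\lambda|G_j|+\lambda^{1-p}|F^i_m|\big)\lesssim\lambda|G|+\lambda^{1-p}|O^i|.
\]
The resulting bound is trivial for $\lambda>1$, and optimising in $\lambda$ yields $|O^i|^{1/p}|G|^{1/p'}$. If $f=\one_F$, then $O^i$ is empty for $i\ge0$ and $|O^i|\le2^{-i}|F|$. Summing in $i$ gives $\int_GM_E\one_F\lesssim|F|^{1/p}|G|^{1/p'}$.
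\end{proof}

For the strong type bound we need an elementary lemma \cite[Lemma 2.2]{HNS}: if $p_0<p<p_1$ and $\|h_i\|_q^q\le(2^iM)^qs_i$ for $q=p_0,p_1$ and all $i\in\Z$, then $\|\sum_ih_i\|_p^p\lesssim\sum_i(2^iM)^ps_i$.

\begin{proof}[Proof of sufficiency in Theorem~\ref{strong thm}]
Put $\beta:=\beta(p)$ and $a_{j,k}:=2^{-k\beta}N(E_j,2^{-k})$. Let $t_j$ be the last term or the limit of $E_j$. Let $E_{j,k}$ consist of the terms whose distance to the next term lies in $(2^{-k-1},2^{-k}]$. These terms are consecutive, and there are $O(a_{j,k}2^{k\beta})$ of them. Summing the gaps shows that they lie within $O(2^{-k(1-\beta)})$ of $t_j$. Moreover, for a small $e>0$,
\[
N(E_{j,k},\delta)\lesssim1+a_{j,k}2^{k\beta}\min\{1,2^{-k}/\delta\}\le\delta^{-\beta}\varphi(\delta),\qquad\varphi(\delta):=\delta^e+a_{j,k}[2^k\delta]^{-e}.
\]
Since $\varphi(\delta)\le[\delta/\delta_*]^e\varphi(\delta_*)$, the set $E_{j,k}$ is admissible for every $\lambda$, with $\beta_0=\beta-e$, $\beta_1=\beta+e$ and $B=C\lambda^{1-p}\varphi(\delta_*)$.

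Let $h$ be $\rho$-atomic on $F$, with $\rho\le1$. By Proposition~\ref{atomic prop}, with $e':=\min\{e,c/2\}$,
\[
|\{M_{E_{j,k}}h>C\lambda\}|\lesssim[\rho/\delta_*]^{-c/2}\,\phi\,\lambda^{-p}|F|,\qquad\phi:=\rho^{e'}+a_{j,k}[2^k\rho]^{-e'}.
\]
Let $\lambda_\rho$ be the level at which $\delta_*=\rho$. Summing over dyadic $\lambda$ gives $\|M_{E_{j,k}}h\|_q^q\lesssim\lambda_\rho^{q-p}\phi|F|$ for all $q$ near $p$.

Now decompose $f$ as in \eqref{CZ}. Put $f_m:=C\sum_i2^if^i_m$ and $w_m:=\sum_i2^{ip}|F^i_m|$, so that $\sum_mw_m\lesssim\|f\|_p^p$. Taking $\rho=2^{l-k}\le1$, dilating by $2^j$ and using the quoted lemma, we obtain
\begin{equation}\label{piece}
\|M_{2^jE_{j,k}}f_{j-k+l}\|_p^p\lesssim\big(2^{(l-k)e'}+a_{j,k}2^{-|l|e'}\big)w_{j-k+l}.
\end{equation}
If $t\in2^jE_{j,k}$ and $l>k\beta$, then the cubes of side $2^{j-k+l}$ have side $\gtrsim|t-2^jt_j|$. Whenever $x-t\gamma(s)$ lies in such a maximal cube of $O^i$, it follows that $\HL f(x-2^jt_j\gamma(s))\gtrsim2^i$. Hence, with $E^*:=\{2^jt_j\}_j$,
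\[
M_Ef\lesssim M_{E^*}\HL f+\sum_{l\in\Z}\Big(\sum_{j,k\,:\,k\beta\ge l}|M_{2^jE_{j,k}}f_{j-k+l}|^p\Big)^{1/p}.
\]
The first operator is bounded on $L^p$ by Theorem~\ref{rwt thm} and interpolation. By \eqref{piece}, \eqref{cond+} and $\beta<1$, the $l$th summand has norm $O(2^{-c|l|}\|f\|_p)$.
\end{proof}

\section{Symmetries and families of curves}\label{sym sec}

A \emph{bounded family} $\fG$ is a set of pairs $(\gamma,D)$, with $\gamma$ a non-degenerate curve and $D\ge1$, on which each of the quantities
\[
D^{-1}\|\gamma\|_\infty,\qquad\|\gamma^{(j)}\|_\infty\quad(j\ge1),\qquad\|\det(\gamma',\dots,\gamma^{(n)})^{-1}\|_\infty
\]
is bounded. For $y\in\R^n$ let $\gamma_y:=\gamma+\sum_{j=1}^ny_j\gamma^{(j)}$. If $c_\fG>0$ is small, then the pairs $(\gamma_y,D)$ with $(\gamma,D)\in\fG$ and $|y|\le c_\fG$ form another bounded family, denoted by $\fG'$.

A \emph{$\lambda$-plank with direction $s$} is a translate of
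\[
\Big\{\sum_{j=1}^ny_j\gamma^{(j)}(s):|y_j|\le\lambda^j\text{ for }1\le j\le n\Big\}.
\]
Given a measurable function $t\colon G\to E$ and an interval $J\subset[0,1]$, the set of \emph{incidences} is
\[
\Omega_J(F,G):=\{(x,s)\in G\times J:x-t(x)\gamma(s)\in F\},\qquad\Omega:=\Omega_{[0,1]}.
\]

Now let $\gamma$ be the curve in Proposition~\ref{atomic prop}. For an interval $J$ with left endpoint $s_J$, let $T_J$ be the matrix with columns $|J|^j\gamma^{(j)}(s_J)$, and put $\gamma_J(v):=T_J^{-1}\gamma(s_J+|J|v)$. By Taylor's theorem, $\gamma_J-\gamma_J(0)$ differs from $(v,v^2/2,\dots,v^n/n!)$ by $O(|J|)$ in every $C^k$ norm. In particular, the pairs $(\gamma_J,|J|^{-n})$ form a bounded family. After cutting $\gamma$ into $O(1)$ arcs and reparametrising, we may also assume the following for all $J$:
\begin{equation}\label{angle}
\text{the osculating hyperplanes of $\gamma_J$ at $v$ and $v'$ make an angle }\gtrsim|v-v'|.
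\end{equation}

The Knapp case is invariant under this rescaling. Suppose $E$ is admissible with $D=1$, and $|J|\ge\lambda$. Then $E$ is also admissible with $(\lambda,D)$ replaced by $(\lambda/|J|,|J|^{-n})$ and the same $N_*$. The map $T_J^{-1}$ turns $A^J_t$ into $|J|A_t^{\gamma_J}$, and $\lambda$-planks with direction in $J$ into $\lambda/|J|$-planks of $\gamma_J$. Both the ratio $|\Omega_J(F,G)|/\fm(F,G)$ and the number $\lambda^n/D$ are unchanged.

\section{The key analytic ingredient}\label{key sec}

\begin{proposition}[One-sided smoothing]\label{smoothing prop}
Let $\gamma$ come from a bounded family $\fG$. Let $R\ge1$ be dyadic, $\e>0$, and $q$ one of the exponents below. There is a probability measure $\varpi$ on $\{|y|\le c_\fG\}$ with the following property. For $f\in L^2$ with $|f|\le1$, $0<\eta\le1$ and $1\le t\le2$, put
\[
H_t:=\Big(|A_tP_Rf|-\eta\int A_t^{\gamma_y}|P_Rf|\ud\varpi(y)\Big)_+.
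\]
Then $\|H_t\|_q^q\lesssim\eta^{-q}\cK\|f\|_2^2$ holds in each of the following situations.
\begin{enumerate}[a)]
\item $n<q\le n+1$ and $\cK=R^{-1}$.
\item $q=n+\frac18$ and $\cK=R^{-q/n+\e}$, after integration over $t\in[1,2]$.
\item $q=\frac52$ and $\cK=R^{-q/n+\e}\fs^{1/(6n^2)}$. Here $\fs\ge1/R$, and the mean of $|f|$ over every $R^{-1/n}$-plank is assumed to be at most $\fs$.
\end{enumerate}
\end{proposition}

It is important that a) involves no loss in $R$. The proof is given in \S\ref{smoothing sec}. We use the proposition in the following form.

\begin{lemma}\label{bilinear lem}
Let $(\gamma,D)\in\fG$, let $E\subset[1,2]$ be finite and let $t\colon G\to E$ be measurable. Let $|f|\le1$ and $\cN:=N(E,1/(RD))$. With $(q,\cK)$ as in a),
\begin{equation}\label{bilinear}
\int_G|A_{t(x)}P_Rf(x)|\ud x\lesssim\eta\sup_{|y|\le c_\fG}\int_GM_E^{\gamma_y}\Phi_R|f|+\eta^{-2}\cK^{1/q}X^{1/q}Y^{1/q'},
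\end{equation}
both for $(X,Y)=(\cN\|f\|_1,|G|)$ (the direct form) and for $(X,Y)=(|G|,\cN\|f\|_1)$ (the dual form).

The direct form also holds in case b), with $RD$ in place of $\cN$, and in case c). The dual form holds in case c) if the plank hypothesis is satisfied, instead of by $f$, by $\one_{t^{-1}(U)}$ for every interval $U$ of length $1/(RD)$.
\end{lemma}

\begin{proof}
Partition $[1,2]$ into equal intervals $U$ of length between $\eta/(2RD)$ and $\eta/(RD)$. At most $O(\cN/\eta)$ of them meet $E$. Pick $t_U\in U$ and let $G_U:=t^{-1}(U)$. On $G_U$ we have
\[
|A_{t(x)}P_Rf-A_{t_U}P_Rf|\lesssim\eta A_{t(x)}\Phi_R|f|,\qquad A^{\gamma_y}_{t_U}\Phi_R|f|\sim A^{\gamma_y}_{t(x)}\Phi_R|f|.
\]
Up to the first term on the right of \eqref{bilinear}, the integral is thus at most $\sum_U\|H_{t_U}\|_q|G_U|^{1/q'}$. H\"older's inequality and $\|f\|_2^2\le\|f\|_1$ give the direct form. In case b), choose $t_U$ so that $\|H_{t_U}\|_q^q$ is at most the mean of $\|H_t\|_q^q$ over $U$.

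For the dual form, write $\int_{G_U}|A_{t_U}P_Rf|=(f*A_{t_U}P_Rg_U)(0)$ with $|g_U|=\one_{-G_U}$, and apply the proposition to $g_U$. Convolutions commute, so the positive average again leads to the first term. The remainder is $O(\eta^{-1}\cK^{1/q}|G_U|^{1/q}\|f\|_1^{1/q'})$. Sum in $U$ by H\"older's inequality.
\end{proof}

\section{Proof of Proposition~\ref{atomic prop}: band-limited estimates}\label{band sec}

Let $(\gamma,D)$ belong to a bounded family and let $E$ be admissible. For a sublinear operator $T$, let $\|T\|_*$ be the least constant such that
\[
\int_G|Tf|\le\|T\|_*\big(\lambda|G|+B\|f\|_1\big)\qquad\text{for all $G$ and all }|f|\le1.
\]
Both $M_EP_Rf$ and $M_E\Phi_Rf$ are dominated by a sum of $\cN=N(E,1/(RD))$ functions $A_t\Phi_R|f|$. The trivial $L^\infty$ and $L^1$ bounds therefore give
\begin{equation}\label{trivial}
\|M_EP_R\|_*+\|M_E\Phi_R\|_*\lesssim\min\{1/\lambda,\ \cN/B\}.
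\end{equation}
Also, $\Phi_R=\sum_{R'\le R}P_{R'}\Phi_R$, and so $\|M_E\Phi_R\|_*\le\sum_{R'\le R}\|M_EP_{R'}\|_*$.

\begin{proposition}\label{band prop}
Put $z:=R\delta_*$. In the focusing case, $\|M_EP_R\|_*\lesssim z^{-c}$ for $z\ge1$. In the Knapp case, for every $\e>0$,
\[
\|M_EP_R\|_*\lesssim\lambda^{-\e}[z]^{-c},\qquad\|M_E\Phi_R\|_*\lesssim\lambda^{-\e}\min\{z,1\}^c.
\]
\end{proposition}

\begin{proof}
Keep $D$, $E$, $\lambda$ and $N_*$ fixed. Let $a_\fG(R)$ be the supremum of $\|M^\gamma_EP_R\|_*$ over $(\gamma,D)\in\fG$, and let $S_\fG(R):=\sum_{R'\le R}a_\fG(R')$. Lemma~\ref{bilinear lem} gives
\begin{equation}\label{recursion}
a_\fG(R)\lesssim\eta S_{\fG'}(R)+\eta^{-2}\Theta,
\end{equation}
where $\Theta^q=\cK(\cN/B)\lambda^{1-q}$ in the direct form and $\Theta^q=\cK\lambda^{-1}(\cN/B)^{q-1}$ in the dual form. We estimate $\cN$ by \eqref{hyp} and choose as follows.
\begin{itemize}
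\item Focusing case, $z\ge1$. Use the dual form of a), with $\beta_1(q-1)<1$. Then $\Theta^q\le z^{\beta_1(q-1)-1}$.
\item Knapp case, $z\le1$. Use the dual form of a), with $q=n+\e$. Then $\Theta^q\le\lambda^{-\e}z^{\beta_0(n-1)-1}$.
\item Knapp case, $z\ge1$, $\beta_1<1$. Use the direct form of a), with $q=n+\e$. Then $\Theta^q\le\lambda^{-\e}z^{\beta_1-1}$.
\item Knapp case, $z\ge1$, $\beta_1=1$. Use b) and $RD\le zN_*$. Then $\Theta^q\le R^\e z^{-1/(8n)}$.
\end{itemize}
For a fixed $0<c_0<1$ and all small $\e$, we thus have $\Theta\le z^{-c_0}$ in the focusing case and $\Theta\le\lambda^{-\e}[z]^{-c_0}$ in the Knapp case.

Fix $R$. Put $Z:=2z$ in the focusing case and $Z:=2R/\lambda$ in the Knapp case. Apply \eqref{recursion} with $\eta=Z^{-\e}$ at each $R'\le R$. In the focusing case do this only for $R'\ge1/\lambda$, since the other terms sum to $O(1)$ by \eqref{trivial}. There are $O(\log Z)$ applications, and so
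\[
S_\fG(R)\lesssim Z^{-\e/2}S_{\fG'}(R)+Z^{3\e}\min\{z,1\}^{c_0}.
\]
This holds for every bounded family. By \eqref{trivial}, every bounded family also satisfies $S_\fG(R)\lesssim Z$. Since $z\ge Z^{-n}$, iterating $O(1/\e)$ times gives $S_\fG(R)\lesssim Z^{3\e}\min\{z,1\}^{c_0}$.

If $z\ge1$, insert this bound for $\fG'$ into \eqref{recursion}, with $\eta=z^{-c_0/3}$. In all cases we find $a_\fG(R)\lesssim Z^{3\e}[z]^{-c_0/3}$. As $\e$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{atomic prop} in the focusing case]
If $\rho\ge\lambda$, then $|f|\lesssim\Phi_{1/\rho}\one_F$, and \eqref{trivial} gives the factor $(\lambda/\rho)^{\beta_0}$. Otherwise put $w:=\lambda/\rho$ and take a dyadic $R_0\sim w^{1/2}/\lambda$ with $R_0\ge1/\lambda$. By Proposition~\ref{band prop}, the frequencies $R>R_0$ contribute $O(w^{-c}\fm(F,G))$. The cancellation of $f$ gives
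\[
\Big|\sum_{R\le R_0}P_Rf\Big|\lesssim R_0\rho\,\Phi_{R_0}\one_F\sim w^{-1/2}\Phi_{R_0}\one_F.
\]
By \eqref{trivial}, this part contributes $O(w^{(\beta_1-1)/2}\fm(F,G))$.
\end{proof}

\section{Proof of Proposition~\ref{atomic prop}: the main argument}\label{main sec}

Throughout this section we are in the Knapp case, and a measurable function $t\colon G\to E$ is fixed. We let $U$ run over a partition of $\R$ into intervals of length $\lambda^n/D$, and put $G_U:=t^{-1}(U)$.

\subsection{Sparse sets}
A set is \emph{$\kappa$-sparse} if it fills at most a proportion $\kappa$ of every $\lambda$-plank. The next lemma holds uniformly over bounded families.

\begin{lemma}\label{sparse lem}
Let $\lambda\le\kappa\le1$ and $\fm\ge\fm(F,G)$. Then $|\Omega(F,G)|\lesssim\lambda^{-\e}\kappa^c\fm$ under any one of the following hypotheses:
\begin{enumerate}[i)]
\item $\min\{\lambda|G|,B|F|\}\lesssim\kappa\fm$;
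\item $F$ is $\kappa$-sparse;
\item every $G_U$ is $\kappa$-sparse.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\one_F=\sum_RP_R\one_F$ and let $w:=\kappa^{-a}$, with $a>0$ small. By Proposition~\ref{band prop}, the terms with $[R\lambda^n]>w$ contribute $O(\lambda^{-\e}w^{-c}\fm)$.

For each of the other $O(\log2w)$ terms, apply Lemma~\ref{bilinear lem} in case c), with $\eta=1/w$. By Proposition~\ref{band prop}, the first term on the right of \eqref{bilinear} is $O(\lambda^{-\e}w^{-1}\fm)$. We have $R^{-1/n}\le w\lambda$ and $\lambda\cN\le wB$. The second term is therefore at most a constant times
\[
\lambda^{-C\e}w^C\fs^c\,(B|F|)^{\alpha}(\lambda|G|)^{1-\alpha},
\]
where $\alpha=2/5$ in the direct form and $\alpha=3/5$ in the dual form.

Under i), use the direct form with $\fs=1$. Under ii), use the direct form, and under iii) the dual form, with $\fs=Cw^C\kappa$. This is legitimate because the sides of $\lambda$-planks and $R^{-1/n}$-planks agree up to a factor $w$, as do $\lambda^n/D$ and $1/(RD)$. In each case we obtain $O(\lambda^{-C\e}w^C\kappa^c\fm)$. It remains to take $a$ small.
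\end{proof}

\subsection{Transverse planks}
Call a set a \emph{$\kappa$-dense union over $I$} if it is a finite disjoint union of sets $S$ with the following property. There is a $\lambda$-plank $P_S$ with direction in $I$ such that $S\subset CP_S$ and $|S|\ge\kappa|P_S|$. Here $CP_S$ is a fixed concentric dilate.

\begin{lemma}\label{overlap lem}
Suppose the curve is one of the $\gamma_J$, and let $I_1,I_2\subset[0,1]$ be at distance at least $\kappa$. Let $Y_1,Y_2\subset Y$ be $\kappa$-dense unions over $I_1$ and $I_2$, respectively. Tile $\R^n$ by cubes $Q$ of side $\lambda^{n-1}$. Then, apart from a set of measure $O(\kappa|Y|)$, the set $Y_1\cap Y_2$ is covered by cubes with $|Y\cap Q|\gtrsim\kappa^5|Q|$.
\end{lemma}

\begin{proof}
Denote the pieces of $Y_1$ by $S_1$ and those of $Y_2$ by $S_2$. A piece $S$ meets $O(|P_S|/(\lambda|Q|))$ cubes, and $\sum_S|P_S|\le2|Y|/\kappa$. Deleting a set of measure at most $\kappa^2\lambda|Q|$ from each $S\cap Q$ therefore removes measure $O(\kappa|Y|)$ in total.

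First delete from $Y_2$ each $S_2\cap Q$ of measure at most $\kappa^2\lambda|Q|$,and call the remainder $Y_2'$. Then delete each $S_1\cap Y_2'\cap Q$ of measure at most $\kappa^2\lambda|Q|$.

Suppose that some $S_1\cap Y_2'\cap Q$ survives. The planks have thickness $\lambda^n$, so \eqref{angle} gives $|S_1\cap S_2\cap Q|\lesssim\kappa^{-1}\lambda^2|Q|$. Hence $Y_2'$ contains $\gtrsim\kappa^3/\lambda$ of the sets $S_2\cap Q$. These sets are disjoint, and each has measure at least $\kappa^2\lambda|Q|$.
\end{proof}

\subsection{Splitting into shorter arcs}
We return to the original curve, with $D=1$. Fix a dyadic number $\rho\le\lambda^n$ and refer to the dyadic cubes of side $\rho$ as \emph{cells}. In this subsection $F$ is a finite union of cells, and so are the subsets of $F$ in the statements.

\begin{lemma}\label{step lem}
There are constants $c_1>0$ and $L_0\ge1$ such that the following holds whenever $L:=|J|/\lambda\ge L_0$. The interval $J$ can be partitioned into intervals $J'$ with $\lambda\le|J'|\le|J|/2$, and there are sets $F_{J'}\subset F$ and $G_{J'}\subset G$, such that
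\[
\sum_{J'}\fm(F_{J'},G_{J'})+L^{c_1}\Big|\Omega_J(F,G)\setminus\bigcup_{J'}\Omega_{J'}(F_{J'},G_{J'})\Big|\le(1+L^{-c_1})\,\fm(F,G).
\]
\end{lemma}

\begin{proof}
Rescale as in \S\ref{sym sec}. Then $J=[0,1]$, $\lambda=1/L$, and the cells have diameter $O(\lambda^n)$. Write $\fm:=\fm(F,G)$. Let $\kappa:=\lambda^a$, let $k\sim L^{3c_1}$ be an integer, and let $\theta:=k^{-2}$. We shall choose $a$ small and then $c_1$ much smaller. In particular $\lambda/\theta\le\kappa\le\theta$. Cut $[0,1]$ into intervals $I$ of length $\theta$.

\smallskip\noindent\textit{Selecting planks.}
Fix $I$. If some $\lambda$-plank $P$ with direction in $I$ satisfies $|F\cap P|\ge\kappa|P|$, remove from $F$ all cells which meet $P$. Repeat with what remains. The process terminates, and the removed set $F_I$ is a $\kappa$-dense union over $I$.

Do the same for each $G_U$, now removing just the intersection with $P$. This gives sets $G_{U,I}$, and we put $G_I:=\bigcup_UG_{U,I}$. After rescaling $I$, the sets $F\setminus F_I$ and $G_U\setminus G_I$ are $\kappa$-sparse. By Lemma~\ref{sparse lem},
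\begin{equation}\label{err1}
|\Omega_I(F,G)\setminus\Omega_I(F_I,G_I)|\lesssim\lambda^{-\e}\kappa^c\fm.
\end{equation}

\smallskip\noindent\textit{Removing overlaps.}
We claim that if $I$ and $I'$ are neither equal nor adjacent, then
\begin{equation}\label{err2}
|\Omega(F_I\cap F_{I'},G)|+|\Omega(F,G_I\cap G_{I'})|\lesssim\lambda^{-\e}\kappa^c\fm.
\end{equation}
Apply Lemma~\ref{overlap lem} with $Y=F$, and with $Y=G_U$ for each $U$. The exceptional sets are handled by Lemma~\ref{sparse lem} i). What remains are sets $F'\subset F$ and $G'_U\subset G_U$, covered by cubes $Q$ in which $F$, respectively $G_U$, has density $\gtrsim\kappa^5$. Take dyadic numbers $R_0\sim\lambda^{-n}$ and $R_1\sim\lambda^{1-n}$. Proposition~\ref{band prop} gives
\begin{equation}\label{thick}
\int_GM_E\Phi_{R_1}\one_F\lesssim\lambda^c\fm.
\end{equation}
Since $\one_{F'}\lesssim\kappa^{-5}\Phi_{R_1}\one_F$, it follows that $|\Omega(F',G)|\lesssim\kappa^{-5}\lambda^c\fm$.

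Next consider $\Omega(F,\bigcup_UG_U')$. By Proposition~\ref{band prop}, the frequencies of $\one_F$ above $R_0/\kappa$ contribute $O(\lambda^{-\e}\kappa^c\fm)$. The rest of $\one_F$ is $O(\kappa^{-n}\Phi_{R_0}\one_F)$. As $|U|\sim1/(R_0D)$, every $x'\in G_U\cap Q$ satisfies
\[
\int_Q\sup_{t\in U}A_t\Phi_{R_0}\one_F\lesssim\int_QA_{t(x')}\Phi_{R_0}\one_F\lesssim|Q|\,M_E\Phi_{R_1}\one_F(x').
\]
Average over $x'$ and sum over the pairs $(U,Q)$ for which $G_U$ has density $\gtrsim\kappa^5$ in $Q$. By \eqref{thick}, the low frequencies contribute $O(\kappa^{-n-5}\lambda^c\fm)$. This proves \eqref{err2} if $a$ is small.

Delete from $F_I$ all the $F_{I'}$ with $I'$ neither equal nor adjacent to $I$, and call the result $F_I^\circ$. Define $G_I^\circ$ in the same way. By \eqref{err1} and \eqref{err2}, if $c_1$ and $\e$ are small, then
\begin{equation}\label{err3}
\Big|\Omega(F,G)\setminus\bigcup_I\Omega_I(F_I^\circ,G_I^\circ)\Big|\lesssim\theta^{-2}\lambda^{-\e}\kappa^c\fm\le\theta\fm.
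\end{equation}

\smallskip\noindent\textit{Grouping intervals.}
A point lies in at most two of the sets $F_I^\circ$, and the corresponding intervals are then adjacent. The same is true for the $G_I^\circ$. Give the common endpoint of two adjacent intervals $I,I'$ the weight $\fm(F_I^\circ\cap F^\circ_{I'},G_I^\circ\cap G^\circ_{I'})$. The weights sum to at most $\fm$, so the endpoints in some residue class modulo $k$ have total weight at most $\fm/k$.

Cut $[0,1]$ at these endpoints, omitting the first and the last. The resulting intervals $J'$ have lengths between $1/k$ and $2/k$. Put $F_{J'}:=\bigcup_{I\subset J'}F_I^\circ$ and $G_{J'}:=\bigcup_{I\subset J'}G_I^\circ$. Then
\[
\sum_{J'}\fm(F_{J'},G_{J'})\le(1+1/k)\fm.
\]
Together with \eqref{err3}, this proves the lemma when $L_0$ is large.
\end{proof}

\begin{proposition}[Inverse theorem]\label{inverse prop}
For every $L\ge L_0$ there are a partition of $[0,1]$ into intervals $J$ with $\lambda\le|J|\le L\lambda$, and sets $F_J\subset F$ and $G_J\subset G$, such that
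\[
\sum_J\fm(F_J,G_J)+L^{c_1}\Big|\Omega(F,G)\setminus\bigcup_J\Omega_J(F_J,G_J)\Big|\lesssim\fm(F,G).
\]
\end{proposition}

\begin{proof}
Start with $([0,1],F,G)$, and apply Lemma~\ref{step lem} to each triple $(J,F_J,G_J)$ until $|J|\le L\lambda$. Lengths are at least halved at each step. Along any branch, the product of the factors $1+(\lambda/|J|)^{c_1}$ is therefore at most $\prod_{i\ge0}(1+2^{-ic_1})$.
\end{proof}

\subsection{Putting everything together}
Take $L=L_0$ in Proposition~\ref{inverse prop}, and use the trivial bound $|\Omega_J(F_J,G_J)|\le L_0\lambda|G_J|$. Since the function $t$ is arbitrary,
\begin{equation}\label{lossless}
\int_GM_E\one_F\lesssim\fm(F,G)
\end{equation}
for every finite union $F$ of dyadic cubes. It remains to gain the factor $[\rho/\lambda^n]^{-c}$ when $f$ is $\rho$-atomic on $F$.

\smallskip\noindent\textit{Large atoms.}
Let $w:=\rho/\lambda^n\ge1$. Choose $E'\subset E$ with at most $N(E,\rho)$ points such that $E$ lies within distance $\rho$ of $E'$. Then $M_Ef\le M_{E'}\one_{F^*}$, where $F^*$ is the union of the dyadic $\rho$-cubes within distance $C\rho$ of $F$.

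Fix $1/(n-1)<\beta'<\beta_0$ and define $\lambda'$ by $(\lambda'/\lambda)^{n\beta'}=w^{\beta'-\beta_0}$. Then
\[
N(E',\delta)\le N_*\Big(\frac{\lambda^n}{\max\{\delta,\rho\}}\Big)^{\beta_0}\le N_*\Big(\frac{(\lambda')^n}{\delta}\Big)^{\beta'}.
\]
So $E'$ is admissible at level $\lambda'$, with the same $N_*$. Now \eqref{lossless} gives $\int_GM_Ef\lesssim(\lambda'/\lambda)\fm(F,G)$, and $\lambda'/\lambda=w^{-c}$.

\smallskip\noindent\textit{Small atoms.}
Let $w:=\lambda^n/\rho\ge1$. Apply Proposition~\ref{inverse prop}, using the cubes of $F$ as cells. This gives
\[
\int_G|A_{t(x)}f|\le CL^{-c_1}\fm(F,G)+\sum_J\int_{G_J}|A^J_{t(x)}(f\one_{F_J})|.
\]
Each $f\one_{F_J}$ still has integral zero on every cell. Rescale $J$. The new level $\lambda_J:=\lambda/|J|$ is at least $1/L$, and the cells now have diameter $O(\lambda_J^n/w)$.

By Proposition~\ref{band prop}, the frequencies above $w^{1/2}\lambda_J^{-n}$ contribute $O(Lw^{-c}\fm(F_J,G_J))$. By cancellation, the rest of $f\one_{F_J}$ is $O(w^{-1/2})$ pointwise, and so contributes $O(w^{-1/2}L\lambda|G_J|)$. Summing in $J$ gives $O((L^{-c_1}+Lw^{-c})\fm(F,G))$. The choice $L=L_0w^{c/2}$ completes the proof of Proposition~\ref{atomic prop}. \qed

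\section{Proof of the one-sided smoothing inequality}\label{smoothing sec}

We may assume that $R$ is large and $\e$ is small. Throughout this section $2<q\le n+1$, and exponents written $C$ depend only on $n$.

\subsection{Localisation along the curve}
Write $\xi_j(s):=\gamma^{(j)}(s)\cdot\xi$. For a dyadic interval $J$ of length $\theta$ let
\[
\zeta=\zeta^J:=(\theta^j\xi_j(s_J))_{j=1}^n,\qquad\zeta':=(\zeta_1,\zeta_2),\qquad\zeta'':=(\zeta_3,\dots,\zeta_n),
\]
and put $\Pi_J(\xi):=\psi\big(10^4|\zeta''|^2/(1+|\zeta'|^2)\big)$.

Fix a small dyadic number $\theta_0$, depending on $\e$ and $\fG$. Let $b_J:=\Pi_J$ if $|J|=\theta_0$. If $|J|<\theta_0$, let $b_J:=\Pi_J-\Pi_{\hat J}$, where $\hat J$ is the parent of $J$. Since $\Pi_J=1$ for $|\xi|\le2R$ once $\theta\ll R^{-1/3}$, there is a finite telescoping sum
\[
A_tP_R=\sum_{|J|\le\theta_0}A_t^J\,b_J(-i\nabla)P_R.
\]

The vectors $\zeta^J$ and $\zeta^{\hat J}$ are related by a bounded linear map with bounded inverse. Hence $b_J$ is a symbol of order zero in $\zeta^J$. For $0\le v\le1$ we have, in $C^2$,
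\[
\big(\gamma(s_J+\theta v)-\gamma(s_J)\big)\cdot\xi=\sum_{j=1}^n\zeta_jv^j/j!+O(\theta|\zeta|).
\]
If $b_J(\xi)\ne0$ and $|\zeta|$ is large, then the first two terms dominate, either for $J$ or for $\hat J$. The first or second derivative test gives
\begin{equation}\label{vdc}
\Big|\int_Je^{-it\gamma(s)\cdot\xi}\ud s\Big|\lesssim\theta(1+|\zeta|)^{-1/2}\qquad\text{on }\operatorname{supp}b_J.
\end{equation}
If $\theta<\theta_0$, then one of $\Pi_J$, $\Pi_{\hat J}$ differs from $1$ wherever $b_J\ne0$. Thus
\begin{equation}\label{high type}
|\zeta''|\gtrsim1+|\zeta'|\qquad\text{on }\operatorname{supp}b_J.
\end{equation}

\subsection{Fourier localisation}
Fix $\theta<\theta_0$ and a dyadic number $K\sim\theta^{-\e}$. Put $r_{n+1}:=R$. Successively for $j=n,\dots,1$, decompose the variable $\xi_j(s_J)$ by a smooth partition of unity which does not depend on $J$. Its members are adapted to intervals with centres $\nu_j$ and lengths $\sim K^{-n}r_j$, where
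\[
r_j:=|\nu_j|+\theta r_{j+1}+R^{1/n}.
\]
As $r_j\ge\theta^nR$, only $O(K^C)$ vectors $\nu$ give a non-zero contribution. We call such a pair $(\theta,\nu)$ a \emph{piece}.

Fix a piece. Let $f_J$ be the corresponding part of $b_J(-i\nabla)P_Rf$, and let $u_J:=A_t^Jf_J$. We have $\max_{j\le n}r_j\sim R$. By \eqref{high type}, on the support of $\widehat{f_J}$,
\[
|\zeta''|\sim|\zeta|\sim\Lambda:=\theta r_1=\max_{j\le n}\theta^jr_j,\qquad\text{and}\qquad\Lambda\gtrsim\max\{1,\theta^nR\}.
\]

\smallskip\noindent\textit{Orthogonality.}
We claim that
\begin{equation}\label{orth}
\sum_{|J|=\theta}\|f_J\|_2^2\lesssim\|f\|_2^2.
\end{equation}
Let $\xi\in\operatorname{supp}\widehat{f_J}$. For some $k\ge3$, the point $s=s_J$ satisfies
\[
|\xi_k(s)|\gtrsim\Lambda\theta^{-k}\qquad\text{and}\qquad|\xi_{k-1}(s)|\lesssim\Lambda\theta^{1-k}.
\]
Also, $|\xi_i|\sim R$ on a neighbourhood of $s_J$ of length $\sim1$, for some $i\ge k$. By Rolle's theorem, the first inequality defines $O(1)$ subintervals of that neighbourhood. On each of them the second inequality confines $s$ to an interval of length $O(\theta)$. So $\xi$ lies in $O(1)$ of the supports, which proves \eqref{orth}.

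\smallskip\noindent\textit{Kernel estimates.}
Put $d_j:=K^n/r_j$ and $\|y\|:=\sum_j|y_j|/d_j$. Let $\omega$ be the probability density proportional to $(1+\|y\|)^{-5n}$. Transport these objects by the map $y\mapsto\sum_jy_j\gamma^{(j)}(s_J)$ to a norm $\|\cdot\|_J$ and a probability density $\omega_J$. The multiplier which takes $P_Rf$ to $f_J$ is a bump function adapted to a box with sides $1/d_j$ in the coordinates $\xi_j(s_J)$. Hence
\[
|f_J|\lesssim\omega_J*|P_Rf|\lesssim1,\qquad|u_J|\lesssim W_J:=A^J_t(\omega_J*|P_Rf|),
\]
and the weights vary slowly:
\begin{equation}\label{slow}
W_J(x+x')\le(1+\|x'\|_J)^{5n}W_J(x).
\end{equation}
Since $\theta r_{j+1}\le r_j\lesssim R$ for all $j\le n$, Taylor's theorem shows that $\|t\sum_jy_j\gamma^{(j)}(s)\|_J\sim\|y\|$ for $s\in J$. Therefore
\begin{equation}\label{W}
\sum_JW_J\lesssim\int A_t^{\gamma_y}|P_Rf|\,\omega(y)\ud y.
\end{equation}
As $d_j\le R^{-1/(2n)}$, the mass of $\omega$ outside $\{|y|\le c_\fG\}$ is $O(R^{-2})$.

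\smallskip\noindent\textit{Intermediate scales.}
Let $(1/\delta_j)_{j=1}^n$ be the least non-decreasing, log-concave majorant of $(r_j)_{j=1}^n$. Put
\[
\delta_{n+1}:=\delta_n\sim1/R,\qquad\sigma_j:=\delta_j/\delta_{j-1},\qquad L_k:=\sigma_{k+1}/\sigma_k.
\]
The sequence $\Lambda\theta^{-j}$ is one such majorant. It equals $r_j$ for $j=1$ and is comparable to $r_j$ for some $j\ge3$. It follows that $\theta\sim\sigma_2\sim\sigma_3\le\dots\le\sigma_{n+1}=1$, and that
\begin{equation}\label{scales}
\prod_{k=3}^nL_k\sim\theta^{-1},\qquad\Lambda\prod_{k=3}^nL_k^k\sim R.
\end{equation}
If $L_k\ge K$, then $r_k=1/\delta_k$ by minimality. Moreover $\theta r_{k+1}\lesssim r_k/K$ and $R^{1/n}\le r_1\lesssim\theta r_k$. In this case, therefore, $|\nu_k|\sim1/\delta_k$.

\subsection{Weighted decoupling}
We use the theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. Suppose that for $1\le i\le K$ the function $g_i$ on $\R^d$ has Fourier support within $O(K^{-d})$ of the arc $\{(v,\dots,v^d):i-1\le Kv\le i\}$. Then, for $2\le r<\infty$,
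\begin{equation}\label{BDG}
\Big\|\sum_ig_i\Big\|_r^r\lesssim K^{\e+(r-d(d+1))_+/2}\Big(\sum_i\|g_i\|_r^2\Big)^{r/2}.
\end{equation}

\begin{lemma}\label{dec lem}
Let $e_k:=k(k-1)/2+1$. For each piece and each $t\in[1,2]$,
\[
\int\Big|\sum_Ju_J\Big|^{2q-2}\Big(\sum_JW_J\Big)^{2-q}\lesssim K^C\prod_{k=3}^nL_k^{(q-e_k)_+}\sum_J\|u_J\|_q^q.
\]
\end{lemma}

\begin{proof}
For a dyadic interval $I$, let $u_I$ and $W_I$ be the sums of $u_J$ and $W_J$ over $J\subset I$. Put $\Psi_I:=|u_I|^{2q-2}W_I^{2-q}$, and note that $\Psi_J\lesssim|u_J|^q$.

Pass from $[0,1]$ to the intervals $J$ in $O(1/\e)$ steps. Each step cuts the intervals $I$ of some length $\tau$ into $K$ equal parts $I'$, or into fewer at the last step. Trivially $\Psi_I\le K^{2q}\sum_{I'}\Psi_{I'}$. All but $O(n^2)$ of the steps satisfy
\[
K^n\sigma_k\le\tau\le K^{-n}\sigma_{k+1}\qquad\text{for some }3\le k\le n,
\]
and for a given $k$ there are at most $\log L_k/\log K$ such steps. It therefore suffices to prove that, at these steps,
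\begin{equation}\label{one step}
\int\Psi_I\lesssim K^{\e+(q-e_k)_+}\sum_{I'}\int\Psi_{I'}.
\end{equation}

The condition on $\tau$ implies that
\begin{equation}\label{dominant}
\tau^j/\delta_j\le K^{-n}\tau^k/\delta_k\qquad\text{for }1\le j\le n+1,\ j\ne k.
\end{equation}
Let $V\colon\R^{k-1}\to\R^n$ be the matrix with columns
\[
v_i:=\frac{i!\,\gamma^{(k-i)}(s_I)}{\nu_k(-\tau)^i},\qquad1\le i\le k-1.
\]
Take $J\subset I$, and expand $\gamma^{(k-i)}(s_I)$ around $s_J$ up to the term containing $\gamma^{(n)}(s_J)$. By \eqref{dominant}, the coefficient of $\gamma^{(j)}(s_J)$ in $v_i$ is $O(K^{-n}\delta_j)$ for $j\ne k$, and the remainder is $O(K^{-n}\delta_n)$. The coefficient of $\gamma^{(k)}(s_J)$ is $\nu_k^{-1}((s_J-s_I)/\tau)^i$. Consequently
\[
\|v_i\|_J\lesssim K^{-n},\qquad v_i\cdot\xi=\Big(\frac{s_J-s_I}{\tau}\Big)^i+O(K^{-n})\quad\text{for }\xi\in\operatorname{supp}\widehat{u_J}.
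\]

Let $\phi$ be a Schwartz function on $\R^{k-1}$ with Fourier support in the unit ball and with $|\phi|\ge1$ on the unit ball. For fixed $x$, the functions $g_{I'}(y):=\phi(K^{-n}y)u_{I'}(x+Vy)$ satisfy the hypothesis of \eqref{BDG} with $d=k-1$. For $r=2q-2$, the constant there is $K^{\e+(q-e_k)_+}$. By H\"older's inequality,
\[
\Big(\sum_{I'}\|g_{I'}\|_r^2\Big)^{q-1}\le W_I(x)^{q-2}\sum_{I'}\|g_{I'}\|_r^r\,W_{I'}(x)^{2-q}.
\]
Using \eqref{slow} to move the weights inside the integrals, we obtain
\[
\int_{|y|\le K^n}\Psi_I(x+Vy)\ud y\lesssim K^{\e+(q-e_k)_+}\sum_{I'}\int\frac{\Psi_{I'}(x+Vy)}{(1+K^{-n}|y|)^{n}}\ud y.
\]
Integration in $x$ gives \eqref{one step}.
\end{proof}

\subsection{Putting everything together}
For each piece let $u:=\sum_Ju_J$. Let $h$ be the restriction of $|u|$ to the set where $|u|>\eta K^{-C_1}\sum_JW_J$. Choose $C_1=C_1(n)$ so large that the sum of $K^{-C_1}$ over all pieces is $O(1)$. Let $\varpi$ be the sum over all pieces of the measures $K^{-C_1}\omega\one_{\{|y|\le c_\fG\}}\ud y$, normalised to have mass $1$.

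After multiplying $\eta$ by a constant, \eqref{W} shows that $H_t$ is at most the sum of three terms: the sum of the functions $h$, the contribution of the $O(1)$ intervals of length $\theta_0$, and an error with $L^q$ norm $O(R^{-2}\|f\|_q)$. The error is acceptable in all three cases. An interval of length $\theta_0$ is treated as a piece by itself, with $\Lambda\sim R$ and $h=|u_J|$. Lemma~\ref{dec lem} gives
\begin{equation}\label{h}
\|h\|_q^q\lesssim\eta^{2-q}K^C\prod_{k=3}^nL_k^{(q-e_k)_+}\sum_J\|u_J\|_q^q.
\end{equation}

\smallskip\noindent\textit{Proof of a).}
By \eqref{vdc} and \eqref{orth},
\begin{equation}\label{inner}
\sum_J\|u_J\|_q^q\lesssim\theta^q\Lambda^{-1}\max_J\|f_J\|_\infty^{q-2}\,\|f\|_2^2.
\end{equation}
For $3\le k\le n$ we have $e_k\ge k+1$, and so $\min\{q,e_k\}-k\ge q-n$. Thus \eqref{scales} yields
\begin{equation}\label{count}
\theta^q\Lambda^{-1}\prod_kL_k^{(q-e_k)_+}\sim R^{-1}\prod_kL_k^{k-\min\{q,e_k\}}\lesssim R^{-1}\theta^{q-n}.
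\end{equation}
If $\e$ is small compared with $q-n$, then the factor $\theta^{q-n}$ absorbs all powers of $K$, and the norms $\|h\|_q$ can be summed over all pieces.

\smallskip\noindent\textit{Proof of b).}
We use the local smoothing theorem of Ko, Lee and Oh \cite[Theorem 1.3 and \S2]{KLO2}. Suppose that $r\ge4n-2$, $\alpha<2$, $\chi\in C_c^\infty((0,1))$, and $\widehat g$ vanishes for $|\xi|\le\Lambda$. Then
\[
\int_1^2\Big\|\int g(\cdot-t\gamma(s))\chi(s)\ud s\Big\|_r^r\ud t\lesssim\Lambda^{-\alpha}\|g\|_r^r.
\]
The constant depends on $\gamma$ only through bounds for its derivatives and its non-degeneracy. Translating $\gamma$ does not change the left-hand side.

We take $r=4n$ and $\alpha=3/2$. The estimate then holds for $\chi=\one_{[0,1]}$ too. Indeed, by rescaling, a smooth Whitney piece of length $\ell$ has norm $O(\ell(\ell^n\Lambda)^{-3/(8n)})$, and this is summable over dyadic $\ell$. Applying the estimate to $\gamma_J$ gives
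\[
\int_1^2\|u_J\|_{4n}^{4n}\ud t\lesssim\theta^{4n}\Lambda^{-3/2}\|f_J\|_2^2.
\]
By H\"older's inequality, \eqref{vdc} and \eqref{orth}, it follows that for $q=n+\frac18$,
\[
\sum_J\int_1^2\|u_J\|_q^q\ud t\lesssim\theta^q\Lambda^{-q/n}\|f\|_2^2.
\]
We therefore gain a factor $\Lambda^{-(q-n)/n}\lesssim(\theta^nR)^{-(q-n)/n}$ in \eqref{count}, whose right-hand side becomes $R^{-q/n}$. Summing over the pieces costs $R^{C\e}$.

\smallskip\noindent\textit{Proof of c).}
Now $q=\frac52<e_3$, so the product in \eqref{h} equals $1$. Put $\mu:=\theta R^{1/n}$ and $X:=\Lambda/\min\{\mu,1\}$. Since $\mu^n\lesssim\Lambda$ and $q/n\le5/6$,
\[
\theta^q\Lambda^{-1}=R^{-q/n}\mu^q\Lambda^{-1}\lesssim R^{-q/n}X^{-1/6}.
\]
Also $d_j\ge\theta^j/\Lambda\gtrsim X^{-n}R^{-j/n}$. The plank hypothesis therefore gives $\|f_J\|_\infty\lesssim\min\{1,X^{n^2}\fs\}$. For the intervals of length $\theta_0$ this bound is trivial, since $X\sim R$. Hence $\|f_J\|_\infty^{q-2}\lesssim X^{1/6}\fs^{1/(6n^2)}$. Insert these bounds into \eqref{inner} and \eqref{h}, and sum over the pieces at a cost of $R^{C\e}$. This completes the proof of Proposition~\ref{smoothing prop}. \qed

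\section{Necessary conditions}\label{nec sec}

There is a point $s_0\in(0,1)$ at which $\gamma,\gamma',\dots,\gamma^{(n-1)}$ are linearly independent. Otherwise the unit normal $\mathbf n$ to the osculating hyperplane would satisfy $\mathbf n\cdot\gamma\equiv0$. Repeated differentiation would give $\mathbf n^{(i)}\cdot\gamma\equiv0$ for $0\le i\le n-1$, and hence $\gamma\equiv0$. After a linear change of variables, we may assume that $\gamma(s_0)=\vec e_n$ and $\gamma^{(j)}(s_0)=\vec e_j$ for $1\le j<n$. Let $I_0$ be a short interval centred at $s_0$.

\subsection{The covering conditions}
By dilation, it is enough to test the operator at unit thickness.

Let $F$ be the unit ball. Then $M_E\one_F\gtrsim2^{-k}$ on the $\frac12$-neighbourhood of $\bigcup_{t\in2^kE_k}t\gamma(I_0)$. This set has measure $\gtrsim2^kN(E_k,2^{-k})$.

Next let $F=[-T,T]^{n-1}\times[-1,1]$, with $T\gg2^k$. Note that $\gamma_n(s)=1+O(|s-s_0|^n)$. Thus $M_E\one_F(x)\gtrsim2^{-k/n}$ whenever $|x_j|\le T/2$ for $j<n$ and $\operatorname{dist}(x_n,2^kE_k)\le\frac12$. This set has measure $\gtrsim N(E_k,2^{-k})|F|$.

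These two examples show that \eqref{cond} is necessary in Theorem~\ref{rwt thm}. In each example the sets for different $k$ have bounded overlap. Summing in $k$, and letting $T\to\infty$, shows that \eqref{cond+} is necessary for $L^p$ boundedness.

\subsection{A family of Cantor sets}
Fix $0<\beta<1$ and a large integer $L$. Choose integers $m_1,\dots,m_L$, each very large in terms of $L$ and its predecessors. Put
\[
\sigma_i:=(m_1\cdots m_i)^{-1},\qquad\delta_i:=\sigma_i^{1/\beta},\qquad\cD:=\Big\{\sum_{i=1}^Lk_i\delta_i:k_i\in\{0,\dots,m_i-1\}\Big\},
\]
with $\sigma_0=\delta_0=1$. Define also the periodic sets
\[
Y_i^\circ:=\delta_i\big(m_i\Z+[-\tfrac1{2L},1]\big),\qquad Y_i:=\delta_i\big(m_i\Z+[-\tfrac1L,1+\tfrac1L]\big).
\]
The ratio $m_i\delta_i/\delta_{i-1}=m_i^{1-1/\beta}$ is as small as we please. The following properties hold, with constants independent of $L$.
\begin{enumerate}[i)]
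\item $N(\cD,\delta)\lesssim\delta^{-\beta}$ for $0<\delta\le1$. For $\delta_i\le\delta\le\delta_{i-1}$, this holds because $\cD$ lies in $1/\sigma_{i-1}$ intervals of length $2m_i\delta_i$. For $\delta<\delta_L$ it follows from $\#\cD=\delta_L^{-\beta}$.
\item For any $u_1,\dots,u_L\in\R$ there is $\tau\in\cD$ with $u_i-\tau\in Y_i^\circ$ for all $i$. To see this, choose the digits $k_i$ in order. The digits after the $i$th contribute at most $\delta_i/(2L)$.
\item Let $l_1,\dots,l_i$ be affine functions on $\R$ with slopes in $[\frac12,2]$. In any unit interval, the set where $l_k\in Y_k$ for $k<i$ and $\operatorname{dist}(l_i,Y_i)\le C\delta_i$ has measure $O(\sigma_i)$. Indeed, each period is much shorter than the intervals of the previous stage. The $k$th condition therefore reduces the measure by a factor $(1+3/L)/m_k$ or better, and the last condition by a factor $O(1/m_i)$.
\end{enumerate}

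\subsection{Proof of Theorem~\ref{counter thm}}
Let $\beta:=p/n=\beta(p)$. For each $L$ and each $\e_L>0$ we construct a finite set $E^L\subset[1,1+\e_L]$ with $N(E^L,\delta)\lesssim\delta^{-\beta}$, for which the relevant operator norm is $\gtrsim L^{1-1/p}$.

This suffices. Choose $\e_L$ decreasing and so small that $\sum_{L'<L}\#E^{L'}\le\e_L^{-\beta}$, and put $E:=\bigcup_LE^L$. For $\e_{L+1}\le\delta<\e_L$ we then have $N(E,\delta)\le\e_L^{-\beta}+N(E^L,\delta)+1\lesssim\delta^{-\beta}$.

\smallskip\noindent\textit{Failure of weak type.}
Take $E^L:=1+\cD$. Let $Z_i$ be the set of points of $Y_1\cap\dots\cap Y_{i-1}$ within $C\delta_i$ of $Y_i$, and put
\[
f(x):=\one_{\{|x|\le C\}}\sum_{i=1}^L\delta_i^{-1/n}\one_{Z_i}(x_n).
\]
The heights grow geometrically, so iii) gives $\|f\|_p^p\lesssim\sum_i\delta_i^{-\beta}\sigma_i=L$. For $|x|\le1$, choose $\tau$ by ii) with all $u_i=x_n-1$. Then $x_n-(1+\tau)\gamma_n(s)\in Z_i$ whenever $|s-s_0|\le\delta_i^{1/n}$. Hence $M_{E^L}f\ge L$ on the unit ball.

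\smallskip\noindent\textit{Failure of restricted weak type.}
Now let $p=n/(n-1)$, so that $p=1+\beta$ and $\delta_i=\sigma_i^{n-1}$. We first construct a set of Kakeya type.

For $s\in I_0$ define $g(s)\in\R^n$ by $g(s)\cdot\gamma(s)=1$ and $g(s)\cdot\gamma^{(j)}(s)=0$ for $1\le j<n$. This vector is close to $\vec e_n$. Divide $I_0$ into $1/\sigma_i$ equal intervals, and for $1\le i\le L$ let $s_i$ be the left endpoint of the one containing $s$. By Taylor's theorem,
\begin{equation}\label{osc}
g(s_i)\cdot\gamma(s)=1+O(\delta_i),\qquad g(s_i)\cdot\gamma'(s)=O(\delta_i).
\end{equation}
For $|w|\le1$, let $\cL_\tau(v)$ be the point with first coordinate $v$ on the line $w-\tau\gamma(s)+\R\gamma'(s)$. Choose $\tau=\tau(w,s)$ by ii), with $u_i=g(s_i)\cdot\cL_0(i)$. Since $\tau\ll1/L$, \eqref{osc} shows that $g(s_i)\cdot\cL_\tau(i)$ lies within $\delta_i/(4L)$ of $Y_i^\circ$.

Let $F_i$ be the closure of the union, over all $(w,s)$, of the segments $\cL_\tau([i,i+1])$. We claim that $|F_i|\lesssim1$. Fix $s_i$, which determines $s_k$ for $k<i$, and put $a:=\gamma'(s_i)/\gamma_1'(s_i)$. A point $y$ on one of the corresponding segments satisfies $\cL_\tau(k)=y-(y_1-k)a+O(L\sigma_i)$ for $0\le k<i$. Together with \eqref{osc}, this gives
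\begin{gather*}
|y-y_1a|\lesssim1,\qquad\operatorname{dist}(g(s_i)\cdot y,Y_i)\lesssim\delta_i,\\
g(s_k)\cdot(y-(y_1-k)a)\in Y_k\quad\text{for }1\le k<i.
\end{gather*}
Applying iii) in the variable $y_n$ shows that these conditions, with $i\le y_1\le i+1$, define a closed set of measure $O(\sigma_i)$. There are $1/\sigma_i$ values of $s_i$, so the claim follows. Choose an open set $O\supset\bigcup_iF_i$ with $|O|\lesssim L$.

Finally, let $\lambda>0$ be very small, and put
\[
E':=1+\lambda\big(\Z\cap[0,\lambda^{-\beta}]\big),\qquad E^L:=E'+\lambda\cD,\qquad F:=\lambda O.
\]
Considering $\delta\le\lambda$ and $\delta\ge\lambda$ separately, i) gives $N(E^L,\delta)\lesssim\delta^{-\beta}$.

Let $x=t'\gamma(s)+\lambda w$ with $t'\in E'$, $s\in I_0$ and $|w|\le1$. These points fill a set of measure $\gtrsim\lambda^{n-1-\beta}$. With $t=t'+\lambda\tau(w,s)$ and $|v|\lesssim L$,
\[
x-t\gamma(s-\lambda v/t')=\lambda\big(w-\tau\gamma(s)+v\gamma'(s)\big)+O_L(\lambda^2).
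\]
The compact set $\bigcup_iF_i$ contains the whole segment $\cL_\tau([1,L+1])$. For small $\lambda$ it follows that $M_{E^L}\one_F(x)\gtrsim\lambda L$. The $p$th power of the restricted weak type norm is therefore at least a constant times
\[
\frac{(\lambda L)^p\,\lambda^{n-1-\beta}}{\lambda^nL}=L^{p-1}.
\]
This completes the proof. \qed

\end{document}
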